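# Sharp bounds for normal subgroups in terms of the largest character degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b(G)$ be the largest irreducible character degree of a finite group $G$. We prove that $G$ has a characteristic abelian subgroup of index at most $b(G)^4$, and that the exponent $4$ is optimal, even for normal abelian subgroups. This is the sharp form of the Isaacs–Passman theorem for normal subgroups, and it settles a question of Pyber. The proof uses von Neumann entropy and does not use the classification of finite simple groups. Using the classification, we also prove the general form of Gluck's conjecture, $|G:\mathbf F(G)|\le b(G)^3$ for all finite groups. Finally, we disprove Navarro's conjecture $\prod_p b(G_p)\le b(G)$ on Sylow subgroups, and prove $\prod_p b(G_p)\le b(G)^2$ for all finite groups.

## 1. Introduction

All groups are finite. Write $b(G)$ for the largest degree of an irreducible complex character of $G$, $\mathbf F(G)$ for the Fitting subgroup, and $G_p$ for a Sylow $p$-subgroup. We consider three problems about how strongly $b(G)$ controls $G$.

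**Abelian normal subgroups.** Every abelian subgroup of $G$ has index at least $b(G)$. Isaacs and Passman [12, 13] proved a converse in the spirit of Jordan's theorem: some abelian subgroup has index bounded in terms of $b(G)$. For nilpotent groups they obtained index at most $b(G)^4$, with a subgroup that need not be normal. Gluck [8] gave a polynomial bound for all groups.

The best previous general bounds are due to Cossey, Halasi, Maróti and Nguyen [5, Theorem 8 and the discussion after it]. They are $b(G)^8$ for an abelian subgroup and $b(G)^{12}$ for a normal or characteristic one, and they depend on the classification of finite simple groups. Pyber asked whether there is always an abelian normal subgroup of index at most $b(G)^3$; see [5, §1].

We determine the exponent. Put
$$\gamma(G)=\prod_{\chi\in\operatorname{Irr}(G)}\chi(1)^{\chi(1)^2/|G|}.$$
This is a weighted geometric mean of the degrees, so $\gamma(G)\le b(G)$.

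**Theorem A.** *Every finite group $G$ has a characteristic abelian subgroup $A$ such that*
$$|G:A|\,|G:C_G(A)|\le\gamma(G)^4\le b(G)^4 .$$
*The exponent is optimal: for every $c<4$ and every $M>0$ there is a group $G$ all of whose abelian normal subgroups have index greater than $M\,b(G)^c$.*

In particular, Pyber's question has a negative answer. The proof of Theorem A does not use the classification.

**The Fitting subgroup.** Gluck [8] conjectured that $|G:\mathbf F(G)|\le b(G)^2$ for solvable $G$. Moretó and Wolf [15] obtained the exponent $3$, Yang [19] obtained approximately $2.595$, and Zhang [20] recently proved the conjecture. For arbitrary groups the best previous exponent was $4$ [5, Theorem 4]. The groups $\mathrm{SL}_2(2^f)$ show that it cannot be less than $3$, and [5, Question 5] asks whether $3$ suffices.

**Theorem B.** *Every finite group $G$ satisfies $|G:\mathbf F(G)|\le b(G)^3$.*

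**Sylow subgroups.** Navarro conjectured that $\prod_p b(G_p)\le b(G)$ for solvable $G$; see [14, Conjecture 5] and [19, §4]. For solvable groups, Yang [19] bounded the product by approximately $b(G)^{3.595}$, and Zhang's theorem improves this to $b(G)^3$.

**Theorem C.** *Every finite group satisfies $\prod_p b(G_p)\le b(G)^2$. However, there is a solvable group with $b(G)=2304$ and $\prod_p b(G_p)=3072$.*

**Method.** To prove Theorem A we realize $4\log\gamma(G)$ as one value of an entropy functional. We show that near-minimizers of this functional remain near-minimizers under a gluing operation. Repeated gluing then produces two commuting characteristic subgroups.

Splitting two objects into a product and a conditioned remainder is the idea of Arıkan's polarization [2]; see [16] for a version with quantum states. Related minimization arguments occur for Brascamp–Lieb inequalities [3, §6] and in the proof of Marton's conjecture [10]. No result of these papers is used below.

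We write $x^g=g^{-1}xg$. We freely use $b(H)\le b(G)\le|G:H|\,b(H)$ for $H\le G$, as well as $b(G/N)\le b(G)$ and $b(G)^2\le|G:Z(G)|$.

## 2. Entropy

Hilbert spaces are complex and finite-dimensional. A *state* is a positive semidefinite operator of trace $1$. The trace norm is $\|\cdot\|_1$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$. Put
$$\mathsf S(\rho)=-\operatorname{Tr}\rho\log\rho,\qquad D(\rho\|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma),\qquad \operatorname{aff}(\rho,\sigma)=\operatorname{Tr}\sqrt\rho\sqrt\sigma .$$
The affinity $\operatorname{aff}$ is defined for all positive semidefinite operators. It is nonnegative, additive on direct sums, multiplicative on tensor products, and at most $(\operatorname{Tr}\rho\operatorname{Tr}\sigma)^{1/2}$.

We use two standard facts [17, §§11.3–11.4].

**(S1)** The entropy $\mathsf S$ is additive on tensor products of states. For a convex combination of states,
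$$\sum p_i\mathsf S(\rho_i)\le \mathsf S\Big(\sum p_i\rho_i\Big)\le\sum p_i\mathsf S(\rho_i)-\sum p_i\log p_i ,$$
with equality on the right if the $\rho_i$ have mutually orthogonal supports.

**(S2)** The function $D$ is jointly convex and $\operatorname{aff}$ is jointly concave. Both statements follow from Lieb's concavity theorem.

For a unitary representation $U$ of a finite group $H$, write $h\cdot Z=U(h)ZU(h)^*$. Its *averaging map* is $\mathcal EZ=|H|^{-1}\sum_h h\cdot Z$.

A *pinching* is a map $Z\mapsto\sum_{i=1}^mP_iZP_i$, where the $P_i$ are orthogonal projections with sum $1$. It is the averaging map of a representation of the cyclic group of order $m$. It commutes with the action of any unitary that permutes the $P_i$.

**Lemma 2.1.** *Let $\mathcal E$ be the averaging map of a representation of $H$. For a state $\rho$, put $I_{\mathcal E}(\rho)=\mathsf S(\mathcal E\rho)-\mathsf S(\rho)$.*

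(a) *$0\le I_{\mathcal E}(\rho)=D(\rho\|\mathcal E\rho)\le\log|H|$.*

(b) *For states $\rho,\sigma$ we have $\operatorname{aff}(\mathcal E\rho,\mathcal E\sigma)\ge\operatorname{aff}(\rho,\sigma)$. If $\mathcal E'$ is an averaging map commuting with $\mathcal E$, then $I_{\mathcal E}(\mathcal E'\rho)\le I_{\mathcal E}(\rho)$.*

(c) *$I_{\mathcal E}(\rho)\ge-\log\big(|H|^{-1}\sum_h\operatorname{aff}(\rho,h\cdot\rho)\big)$.*

(d) *For fixed $|H|$, we have $I_{\mathcal E}(\rho)\to0$ as $\|\rho-\mathcal E\rho\|_1\to0$, uniformly in the representation and its dimension.*

*Proof.* (a) The inequalities follow from (S1). The equality holds because $\log\mathcal E\rho$ is $H$-invariant.

(b) Apply (S2) and unitary invariance. For the second statement, note that $I_{\mathcal E}(\mathcal E'\rho)=D(\mathcal E'\rho\|\mathcal E'\mathcal E\rho)$.

(c) This is a form of Holevo's cutoff-rate bound. Let $\sigma=\mathcal E\rho$. Take orthonormal eigenbases $(u_i)$ of $\rho$ and $(v_j)$ of $\sigma$, with eigenvalues $p_i$ and $q_j$. Jensen's inequality for the weights $p_i|\langle u_i,v_j\rangle|^2$ gives
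$$D(\rho\|\sigma)=-2\sum_{i,j}p_i|\langle u_i,v_j\rangle|^2\log\sqrt{q_j/p_i}\ \ge\ -2\log\operatorname{aff}(\rho,\sigma).$$
The map $\mathcal E$ is an orthogonal projection for the Hilbert–Schmidt inner product, and it fixes the unit vector $\sqrt\sigma$. Hence
$$\operatorname{aff}(\rho,\sigma)^2\le\|\mathcal E(\sqrt\rho)\|_2^2=|H|^{-1}\sum_h\operatorname{aff}(\rho,h\cdot\rho).$$

(d) We use the argument of Alicki and Fannes [1]. Write $\rho-\mathcal E\rho=\varepsilon(\tau_+-\tau_-)$, where $\tau_\pm$ are states and $\varepsilon=\frac12\|\rho-\mathcal E\rho\|_1$. Put $t=\varepsilon/(1+\varepsilon)$ and
$$\omega=(1-t)\rho+t\tau_-=(1-t)\mathcal E\rho+t\tau_+ .$$
The function $I_{\mathcal E}$ is convex by (a) and (S2), and it vanishes at $\mathcal E\rho$. So $I_{\mathcal E}(\omega)\le t\log|H|$. By (S1),
$$I_{\mathcal E}(\omega)\ge(1-t)I_{\mathcal E}(\rho)+t\log t+(1-t)\log(1-t).$$
These two inequalities prove (d). ∎

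## 3. Proof of the bound in Theorem A

Fix $G$, and put $\Gamma=G\times G$ and $\ell=\log|G|$.

### 3.1. The functional

A *system* $X$ consists of:

- a Hilbert space with an orthogonal decomposition $\mathcal H=\bigoplus_{g,z\in G}\mathcal H_{g,z}$, in which zero summands are allowed;
- a unitary representation $U$ of $\Gamma$ with $U(x,y)\mathcal H_{g,z}=\mathcal H_{g,\,xzy^{-1}}$;
- a state $\rho$ supported on $\bigoplus_g\mathcal H_{g,g}$.

We call $(g,z)$ the *labels*, and we express the last condition by saying that $\rho$ is supported where $z=g$. Any function of the labels defines a pinching, by grouping the summands on which it takes the same value.

Let $P_g$ be the projection onto $\bigoplus_z\mathcal H_{g,z}$. Let $\mathcal P$ be the pinching by the first label, and let $\mathcal T$ be the averaging map of $\Gamma$. These two maps commute. Define
$$\alpha(X)=\mathsf S(\mathcal T\rho)-\mathsf S(\rho),\qquad \beta(X)=\mathsf S(\mathcal T\mathcal P\rho)-\mathsf S(\rho),\qquad \kappa(X)=\mathsf S(\mathcal P\rho)-\mathsf S(\rho),$$
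and
$$\Psi(X)=2\alpha(X)-\beta(X).$$
By Lemma 2.1(b), $\alpha\ge I_{\mathcal T}(\mathcal P\rho)=\beta-\kappa$. Therefore
$$\Psi(X)\ge I_{\mathcal T}(\mathcal P\rho)-\kappa(X)\ge-\ell. \tag{1}$$
Let $\Psi_*$ be the infimum of $\Psi$ over all systems, of all dimensions. It is finite by (1).

**Lemma 3.1.** *$\Psi_*\le4\log\gamma(G)$.*

*Proof.* Let $\mathcal H$ have orthonormal basis $(e_{g,z})$, with $U(x,y)e_{g,z}=e_{g,xzy^{-1}}$. Let $\rho$ be the projection onto $\xi=|G|^{-1/2}\sum_ge_{g,g}$. Then $\mathsf S(\rho)=0$ and $\mathcal T\mathcal P\rho$ is scalar, so $\beta=2\ell$.

The nonzero eigenvalues of $\mathcal T\rho$ are those of the Gram matrix $\big(|\Gamma|^{-1}\psi(s^{-1}t)\big)_{s,t\in\Gamma}$, where
$$\psi(x,y)=\langle\xi,U(x,y)\xi\rangle=\frac{\#\{g:x^g=y\}}{|G|}=\frac1{|G|}\sum_{\chi\in\operatorname{Irr}(G)}\chi(x)\overline{\chi(y)} .$$
For $\eta\in\operatorname{Irr}(\Gamma)$, the matrix $\big(|\Gamma|^{-1}\eta(s^{-1}t)\big)$ is $\eta(1)^{-1}$ times a projection of rank $\eta(1)^2$. These projections are mutually orthogonal. Thus each $\chi$ contributes the eigenvalue $1/(|G|\chi(1)^2)$ with multiplicity $\chi(1)^4$. It follows that $\alpha=\ell+2\log\gamma(G)$, so $\Psi=4\log\gamma(G)$. ∎

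Our goal is now to find a characteristic subgroup $K$ with $\Psi_*\ge\log\big(|G:K|\,|G:C_G(K)|\big)$.

### 3.2. Gluing

Let $X_1,X_2$ be systems. The space $\mathcal H_1\otimes\mathcal H_2$ has labels $(g_1,z_1,g_2,z_2)$, an action of $\Gamma\times\Gamma$, and the state $\rho=\rho_1\otimes\rho_2$. Let $\mathcal M$ be the averaging map of the subgroup $\{((1,m),(m,1)):m\in G\}$. This subgroup preserves both $g_1g_2$ and $z_1z_2$.

Define the system $X_1*X_2$ on $\mathcal H_1\otimes\mathcal H_2$ as follows:

- its labels are $(g_1g_2,\ z_1z_2)$;
- $(x,y)$ acts by $U_1(x,1)\otimes U_2(1,y)$;
- its state is $\mathcal M\rho$.

**Proposition 3.2.** *There is a system $X^-$ with*
$$\Psi(X_1*X_2)+\Psi(X^-)\le\Psi(X_1)+\Psi(X_2).$$
*Consequently the nonnegative function $\Psi-\Psi_*$ is subadditive under gluing.*

*Proof.* Let $\mathcal P^+$ be the pinching by $g_1g_2$. Let $\mathcal T_{12}$ and $\mathcal L$ be the averaging maps of $\Gamma\times\Gamma$ and of its subgroup
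$$\Lambda=\{((x,m),(m,y)):x,m,y\in G\}.$$
The map $\mathcal P^+$ commutes with $\mathcal M$, $\mathcal L$ and $\mathcal T_{12}$. Put $\sigma=\mathcal L\mathcal P^+\rho$.

The translate of $\rho$ by $((1,m),(m,1))$ is supported where $z_1=g_1m^{-1}$. These supports are orthogonal for distinct $m$, so $\mathsf S(\mathcal M\rho)=\mathsf S(\rho)+\ell$. Hence
$$\alpha(X_1*X_2)=\mathsf S(\mathcal L\rho)-\mathsf S(\rho)-\ell,\qquad \beta(X_1*X_2)=\mathsf S(\sigma)-\mathsf S(\rho)-\ell. \tag{2}$$

Since $\rho$ is supported where $z_1=g_1$ and $z_2=g_2$, the operator $\mathcal P^+\rho$ is block diagonal with respect to the value of $z_1z_2$. The group $\Lambda$ permutes these values transitively. Therefore
$$\sigma=\frac1{|G|}\sum_{c\in G}\sigma_c,$$
where $\sigma_c$ is a state supported where $z_1z_2=c$, and $\Lambda$ permutes the $\sigma_c$ transitively. For the block $\sigma_1$ belonging to the identity element, this gives
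$$\mathsf S(\sigma_1)=\mathsf S(\sigma)-\ell,\qquad \mathcal T_{12}\sigma_1=\mathcal T_{12}\sigma.$$

Define $X^-$ on $\mathcal H_1\otimes\mathcal H_2$ with labels $(z_2^{-1},z_1)$, action $U_1\otimes1$, and state $\sigma_1$. This is a system, because $\sigma_1$ is supported where $z_1=z_2^{-1}$. Its averaging map $\mathcal T^-$ is that of $\Gamma\times1$, and its pinching $\mathcal P^-$ is the pinching by $z_2$.

The state $\sigma_1$ is invariant under $\Sigma=\{((x,m),(m,x)):x,m\in G\}$, and $(\Gamma\times1)\Sigma=\Gamma\times\Gamma$. Thus
$$\mathcal T^-\sigma_1=\mathcal T_{12}\sigma_1=\mathcal T_{12}\sigma=\mathcal T_{12}\mathcal P^+\rho. \tag{3}$$
By (3) and Lemma 2.1(b),
$$\alpha(X^-)=I_{\mathcal T_{12}}(\mathcal P^+\mathcal L\rho)+\ell\le I_{\mathcal T_{12}}(\mathcal L\rho)+\ell=\mathsf S(\mathcal T_{12}\rho)-\mathsf S(\mathcal L\rho)+\ell .$$
Adding (2) gives
$$\alpha(X_1*X_2)+\alpha(X^-)\le\alpha(X_1)+\alpha(X_2). \tag{4}$$

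Next, $\mathcal P^-\mathcal P^+\rho=\mathcal P\rho_1\otimes\mathcal P\rho_2$. Indeed, $\rho$ is supported where $z_2=g_2$, and the pair $(g_1g_2,g_2)$ determines $(g_1,g_2)$. Since $\mathcal P^-$ commutes with $\mathcal T^-$ and $\mathcal T_{12}$, equation (3) gives
$$\mathcal T^-\mathcal P^-\sigma_1=\mathcal T\mathcal P\rho_1\otimes\mathcal T\mathcal P\rho_2 .$$
Hence $\beta(X^-)=\mathsf S(\mathcal T\mathcal P\rho_1)+\mathsf S(\mathcal T\mathcal P\rho_2)-\mathsf S(\sigma)+\ell$. Adding (2) gives
$$\beta(X_1*X_2)+\beta(X^-)=\beta(X_1)+\beta(X_2). \tag{5}$$
The first assertion follows from (4) and (5). The second follows because $\Psi(X^-)\ge\Psi_*$. ∎

### 3.3. The two terms in (1) under gluing

For $K\trianglelefteq G$, let $\mathcal P_K$ be the pinching by the coset $gK$ of the first label. Put $\kappa_K(X)=I_{\mathcal P_K}(\rho)$.

**Lemma 3.3.** *We have*
$$\kappa(X)\le\kappa_K(X)+\log|K|,\qquad \kappa_K(X_1*X_2)\le\kappa_K(X_1)+\kappa_K(X_2).$$

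*Proof.* Choose a transversal $T$ for $K$ in $G$. Then $\mathcal P$ is $\mathcal P_K$ followed by the pinching with the $|K|$ projections $\sum_{t\in T}P_{tk}$, for $k\in K$. So the first inequality follows from Lemma 2.1(a).

Let $\mathcal P_K^+$ be the pinching by $g_1g_2K$. By Lemma 2.1(b),
$$\kappa_K(X_1*X_2)\le I_{\mathcal P_K^+}(\rho_1\otimes\rho_2).$$
The pinching by the pair $(g_1K,g_2K)$ refines $\mathcal P_K^+$, and further pinching does not decrease entropy. This proves the second inequality. ∎

For a system $X$, write $\rho_{[g]}=P_g\rho P_g$. For $x\in G$, define
$$u_X(x)=\sum_{y\in G}\operatorname{aff}\big(\mathcal P\rho,(x,y)\cdot\mathcal P\rho\big)=\sum_{g\in G}\operatorname{aff}\big(\rho_{[g]},(x,x^g)\cdot\rho_{[g]}\big). \tag{6}$$
The sums agree because $(x,y)\cdot\rho_{[g]}$ is supported on $\mathcal H_{g,xgy^{-1}}$, which is orthogonal to $\mathcal H_{g,g}$ unless $y=x^g$. The term indexed by $g$ is at most $\operatorname{Tr}\rho_{[g]}$, so $0\le u_X\le1$.

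Combining (1), Lemma 2.1(c) and Lemma 3.3, we get, for every $K\trianglelefteq G$,
$$\Psi(X)\ge2\ell-\log\sum_{x\in G}u_X(x)-\log|K|-\kappa_K(X). \tag{7}$$

**Lemma 3.4.** *For all $x\in G$,*
$$u_{X_1*X_2}(x)\le u_{X_1}(x)\,\max_{g\in G}u_{X_2}(x^g).$$

*Proof.* Apply the pinching by $(g_1,g_2)$ to both arguments in the first sum in (6). By Lemma 2.1(b),
$$u_{X_1*X_2}(x)\le\sum_y\operatorname{aff}(\omega,(x,y)\cdot\omega),$$
where
$$\omega=\frac1{|G|}\sum_{g,h,m}\big((1,m)\cdot\rho_{1,[g]}\big)\otimes\big((m,1)\cdot\rho_{2,[h]}\big).$$
The term of $\omega$ indexed by $(g,h,m)$ is supported on the summand with labels $(g,\,gm^{-1},\,h,\,mh)$. Distinct terms therefore have orthogonal supports.

The term of $(x,y)\cdot\omega$ indexed by $(g,h,m')$ has labels $(g,\,xgm'^{-1},\,h,\,m'hy^{-1})$. The two lists of labels agree exactly when $m'=mx^g$ and $y=x^{gh}$. Summing over $m$ and $y$, our upper bound becomes
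$$\sum_{g,h}\operatorname{aff}\big(\rho_{1,[g]},(x,x^g)\cdot\rho_{1,[g]}\big)\,\operatorname{aff}\big(\rho_{2,[h]},(x^g,x^{gh})\cdot\rho_{2,[h]}\big).$$
For each $g$, the sum of the second factor over $h$ is $u_{X_2}(x^g)$. ∎

The *reverse* $\bar X$ of $X$ has the same space and state as $X$. Its labels are $(g^{-1},z^{-1})$ and its action is $\bar U(x,y)=U(y,x)$. It is a system with the same values of $\Psi$ and $\kappa_K$ as $X$.

Put $c_{g,h}(X)=\|P_g\rho P_h\|_1\in[0,1]$. The next lemma is where commutation in $G$ enters.

**Lemma 3.5.** *If $x$ does not commute with $gh^{-1}$, then*
$$u_{X*\bar X}(x)\le1-\tfrac18\,c_{g,h}(X)^4.$$

*Proof.* Write $c=c_{g,h}(X)$ and $k=gh^{-1}$. We use the original labels of $X$ on both factors of $\mathcal H\otimes\mathcal H$. In $X*\bar X$, the projection belonging to first label $1$ is then $\sum_aP_a\otimes P_a$, and $(x,x)$ acts by $U(x,1)\otimes U(x,1)$.

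Let $\tau$ be the compression of the state of $X*\bar X$ by this projection, and let $\tau'=(x,x)\cdot\tau$. By (6),
$$1-u_{X*\bar X}(x)\ge\operatorname{Tr}\tau-\operatorname{aff}(\tau,\tau')=\tfrac12\|\sqrt\tau-\sqrt{\tau'}\|_2^2\ge\tfrac18\|\tau-\tau'\|_1^2 .$$
The last step is Cauchy–Schwarz applied to
$$\tau-\tau'=\sqrt\tau(\sqrt\tau-\sqrt{\tau'})+(\sqrt\tau-\sqrt{\tau'})\sqrt{\tau'}.$$
It remains to prove $\|\tau-\tau'\|_1\ge c^2$.

Consider the block
$$T=(P_g\otimes P_g)\,\tau\,(P_h\otimes P_h)=\frac1{|G|}\sum_mR_m\otimes R_m,\qquad R_m=(1,m)\cdot(P_g\rho P_h).$$
The operator $R_m$ maps $\mathcal H_{h,hm^{-1}}$ into $\mathcal H_{g,gm^{-1}}$ and vanishes on all other summands. The terms of $T$ thus have mutually orthogonal initial spaces and mutually orthogonal ranges. Hence $\|T\|_1=c^2$.

Moreover, $T$ changes the label $z_1$ to $kz_1$. So does the partial isometry $W$ in the polar decomposition $T=W|T|$, since $W$ is the sum of the partial isometries of the individual terms.

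The corresponding block $T'=(x,x)\cdot T$ of $\tau'$ changes $z_1$ to $xkx^{-1}z_1$. Since $xkx^{-1}\ne k$, we have $\operatorname{Tr}W^*T'=0$. Therefore
$$\|\tau-\tau'\|_1\ge\|T-T'\|_1\ge|\operatorname{Tr}W^*(T-T')|=\|T\|_1=c^2. \qquad ∎$$

### 3.4. Finding the subgroup

Choose systems $X_j$ with $\Psi(X_j)\to\Psi_*$.

We first make them symmetric. An automorphism $\varphi$ of $G$ twists a system: replace the labels by $(\varphi(g),\varphi(z))$ and the action by $U(\varphi^{-1}(x),\varphi^{-1}(y))$. Replace $X_j$ by the orthogonal direct sum of all its twists, with the uniform mixture of their states. By (S1), this does not change $\Psi(X_j)$. We now have
$$c_{\varphi(g),\varphi(h)}(X_j)=c_{g,h}(X_j)\qquad\text{for all }\varphi\in\operatorname{Aut}(G).$$

Pass to a subsequence along which every $c_{g,h}(X_j)$ converges, say to $c_{g,h}$. Define
$$K=\langle gh^{-1}:c_{g,h}>0\rangle,\qquad C=C_G(K).$$
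Both subgroups are characteristic.

If $\rho_j$ is the state of $X_j$, then
$$\|\rho_j-\mathcal P_K\rho_j\|_1\le\sum_{gh^{-1}\notin K}c_{g,h}(X_j)\longrightarrow0 .$$
So $\kappa_K(X_j)\to0$ by Lemma 2.1(d).

Put $Y_{j,1}=X_j*\bar X_j$ and $Y_{j,n+1}=Y_{j,n}*Y_{j,1}$. Each $x\notin C$ fails to commute with some $gh^{-1}$ for which $c_{g,h}>0$. By Lemma 3.5, there is $\delta\in(0,1)$ such that $u_{Y_{j,1}}\le1-\delta$ on $G\setminus C$ for all large $j$. The set $G\setminus C$ is closed under conjugation, so Lemma 3.4 gives, for these $j$,
$$\sum_xu_{Y_{j,n}}(x)\le|C|+|G|(1-\delta)^n .$$

Now apply Proposition 3.2, inequality (7) and Lemma 3.3:
$$\begin{aligned}\Psi_*+2n\big(\Psi(X_j)-\Psi_*\big)&\ge\Psi(Y_{j,n})\\&\ge2\ell-\log\big(|C|+|G|(1-\delta)^n\big)-\log|K|-2n\,\kappa_K(X_j).\end{aligned}$$
Let $j\to\infty$ with $n$ fixed, and then let $n\to\infty$. We obtain $\Psi_*\ge\log(|G:K|\,|G:C|)$. By Lemma 3.1,
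$$|G:K|\,|G:C|\le\gamma(G)^4 .$$

Finally, $A=K\cap C=Z(K)$ is characteristic and abelian, and $KC\le C_G(A)$. Hence
$$|A|\,|C_G(A)|\ge|K\cap C|\,|KC|=|K|\,|C|.$$
This proves the bound in Theorem A. ∎

## 4. The exponent 4 is optimal

Let $k$ be an odd positive integer and $p$ an odd prime. Put
$$E=\mathbb F_p^{2k+1},\qquad V=\textstyle\bigwedge^kE,\qquad Z=\bigwedge^{2k}E.$$
Since $k$ is odd, the wedge product $V\times V\to Z$ is alternating. Let $P=V\times Z$ with multiplication
$$(v,z)(v',z')=\big(v+v',\ z+z'+\tfrac12v\wedge v'\big).$$
The commutator of these two elements is $(0,v\wedge v')$. Let $Q\le\mathrm{GL}(E)$ be the group of signed permutation matrices, and put $G=P\rtimes Q$. The order of $Q$ does not depend on $p$.

*Abelian normal subgroups.* The standard basis vectors of $V$ afford distinct linear characters of the diagonal subgroup of $Q$, and $Q$ permutes the lines they span transitively. So $V$ is an irreducible $Q$-module.

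Let $A\trianglelefteq G$ be abelian. The image of $A\cap P$ in $V$ is a submodule on which the wedge product vanishes. It cannot be $V$, so it is zero. Hence
$$|G:A|\ge|P:A\cap P|\ge|V|=p^{\binom{2k+1}{k}} .$$

*Character degrees.* A linear character of $Z$ corresponds to a linear form $f$ on $Z$. The irreducible characters of $P$ over it have degree $p^{r/2}$, where $r$ is the rank of the alternating form $f(v\wedge v')$.

Every nonzero $f$ has the form $z\mapsto z\wedge e\in\bigwedge^{2k+1}E\cong\mathbb F_p$, with $0\ne e\in E$. The radical of the alternating form is then $\{v:v\wedge e=0\}=e\wedge\bigwedge^{k-1}E$, which has codimension $\binom{2k}k$. Thus
$$p^{\frac12\binom{2k}k}=b(P)\le b(G)\le|Q|\,p^{\frac12\binom{2k}k}.$$

Since $2\binom{2k+1}k/\binom{2k}k=4-\frac2{k+1}$, every abelian normal subgroup $A$ satisfies
$$|G:A|\ge\big(b(G)/|Q|\big)^{4-2/(k+1)} .$$
Given $c<4$, fix $k$ with $4-2/(k+1)>c$ and let $p\to\infty$. This completes the proof of Theorem A. ∎

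The case $k=3$ gives the exponent $7/2$, which already answers Pyber's question.

## 5. Proof of Theorem C

**The bound.** Take $A$ as in Theorem A and put $C=C_G(A)$. Both subgroups are normal, and $G_p\cap A$ is central in $G_p\cap C$. Hence
$$b(G_p)\le|G:C|_p\,|C:A|_p^{1/2}.$$
Multiplying over all primes gives
$$\prod_pb(G_p)\le\big(|G:A|\,|G:C|\big)^{1/2}\le b(G)^2 .$$

**The counterexample.** Let $Q$ be extraspecial of order $27$ and exponent $3$, with centre $Z$. Let $t$ be an automorphism of order $4$ that centralizes $Z$ and acts on $Q/Z$ as an element of order $4$ of $\mathrm{SL}_2(3)$. Put $H=Q\rtimes\langle t\rangle$.

Let $\Omega$ be the set of nine cosets in $H$ of the cyclic group $Z\times\langle t\rangle$ of order $12$. The subgroup $Z$ acts trivially on $\Omega$. Since $t^2$ inverts $Q/Z$, the orbits of $\langle t\rangle$ on $\Omega$ have lengths $1,4,4$.

Let $D_8$ be dihedral of order $8$, with central involution $z$. Put
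$$N=D_8^{\Omega}/\langle(z,\dots,z)\rangle,\qquad G=N\rtimes H,$$
where $H$ permutes the coordinates. The group $G$ is solvable.

The irreducible characters $\theta$ of $N$ are the products of nine irreducible characters of $D_8$ in which the unique nonlinear character occurs an even number $j$ of times. Such a character has degree $2^j$. There are two cases.

- If $j=8$, the stabilizer of $\theta$ in $H$ is the stabilizer of the one remaining coordinate. It is cyclic of index $9$. So every irreducible character of $G$ over $\theta$ has degree $9\cdot2^8$.
- If $j\le6$, every irreducible character of $G$ over $\theta$ has degree at most $|G:N\times Z|\cdot2^6=36\cdot2^6=9\cdot2^8$.

Thus $b(G)=9\cdot2^8=2304$.

Now take $j=8$, with the remaining coordinate in a regular orbit of $\langle t\rangle$. Then $\theta$ induces irreducibly to $G_2=N\langle t\rangle$, so $b(G_2)=4\cdot2^8$. Also $b(G_3)=b(Q)=3$. Hence $b(G_2)\,b(G_3)=3072$. ∎

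Direct powers of this group show that Navarro's inequality does not hold even up to a multiplicative constant.

## 6. Proof of Theorem B

We use the following published results.

**(P1)** A solvable group $H$ acting faithfully and completely reducibly on a finite module, possibly of mixed characteristic, has an orbit of length at least $|H|^{1/3}$ ([15]; see also [5, Lemma 11]).

**(P2)** For a solvable permutation group $P$, some colouring of the points with at most five colours is preserved only by the identity [18]. Encoding the colours in binary gives three subsets whose stabilizers intersect trivially. So some subset $\Delta$ satisfies $|P:P_\Delta|^3\ge|P|$.

**(P3)** A nilpotent permutation group of degree $n$ has order at most $2^{n-1}$ [6].

**(P4)** The Steinberg character $\mathrm{St}$ of a simple group $S$ of Lie type extends to $\operatorname{Aut}(S)$ [7].

As in Zhang's reduction [20], we use the character degrees of a stabilizer as well as its index.

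**Lemma 6.1.** *Let $N\le L$ be normal subgroups of $G$. If $\theta\in\operatorname{Irr}(N)$ extends to its stabilizer $T=G_\theta$, then*
$$b(G)\ge\theta(1)\,|L:L_\theta|\,b(G/L).$$

*Proof.* Gallagher's theorem and the Clifford correspondence [11, 6.17 and 6.11] give $b(G)\ge\theta(1)|G:T|\,b(T/N)$. We have $|G:T|=|G:TL|\,|L:L_\theta|$. Since $TL/L$ is a quotient of $T/N$, we also have $b(G/L)\le|G:TL|\,b(T/N)$. ∎

### 6.1. Simple groups

Let $S$ be a nonabelian simple group and $O=\operatorname{Out}(S)$. Call $\chi\in\operatorname{Irr}(S)$ *good* if it extends to its stabilizer in $\operatorname{Aut}(S)$. This holds whenever $O_\chi$ has cyclic Sylow subgroups [11, 11.22 and 11.31]. For $D\le O$, put
$$w_D(\chi)=\frac{\big(\chi(1)\,|D:D_\chi|\big)^3}{|S|\,|D|}\ \ge\ \frac{\chi(1)^3\,|D:D_\chi|^2}{|S|\,|O_\chi|}. \tag{8}$$

**Lemma 6.2.** *At least one of the following holds.*

(I) *Some good character $\chi$ satisfies $\chi(1)^3\ge2|\operatorname{Aut}(S)|$.*

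(II) *There is an integer $d$ such that, for every $D\le O$, there are good characters $\chi,\psi$ with $\chi(1)=d\ne\psi(1)$ and $w_D(\chi)\,w_D(\psi)\ge1$.*

*Proof.* We use the classification. Data for individual groups come from [4], and orders and automorphisms of groups of Lie type from [9, Chapter 2].

*Sporadic groups, the Tits group, and $A_m$ for $m\ge7$.* Here $|O|\le2$, so all characters are good. Let $k(S)$ be the number of conjugacy classes. Since $b(S)^2\ge|S|/k(S)$, condition (I) follows from $|S|\ge4|O|^2k(S)^3$. This holds for the sporadic groups and the Tits group.

For $A_m$ it suffices that $m!\ge256\,p(m)^3$, where $p(m)$ is the partition function. This is true for $m=12$, where $p(12)=77$. It follows for larger $m$ from $p(m+1)\le2p(m)$. For $m=7,8,9,10,11$, characters of degrees $35,70,216,567,2310$ respectively give (I).

*Lie type other than $A_1$.* Let the ambient root system have rank $r$ and $\nu$ positive roots. Normalize the field parameter $q$ so that $\mathrm{St}(1)=q^\nu$. Write $q=p^f$, except for Suzuki and Ree groups, where $q^2=p^f$.

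The group of inner-diagonal automorphisms has order less than $q^{2\nu+r}$. Let $a$ be its index in $\operatorname{Aut}(S)$. By (P4), condition (I) holds if
$$q^{\nu-r}\ge2a. \tag{9}$$

- For Suzuki and Ree groups, $a=f$ and $\nu-r\ge2$. So (9) follows from $p^f\ge2f$.
- In type $D_4$, twisted or not, $a\le6f$ and $\nu-r=8$. So (9) holds.
- In the remaining types, $a\le2f$. Outside type $A_2$ we have $\nu-r\ge2$, and (9) follows from $q^2\ge4f$.
- In type $A_2$, twisted or not, we need $q\ge4f$. This holds unless $q\in\{2,3,4,8\}$.

The only simple group of type $A_2$ with $q=2$ is $\mathrm{PSL}_3(2)\cong\mathrm{PSL}_2(7)$, which is treated below. Six groups remain.

| $S$ | order of $O$ | order of $\operatorname{Aut}(S)$ | $\mathrm{St}(1)$ | $\psi(1)$ |
|---|---|---|---|---|
| $\mathrm{PSL}_3(3)$ | 2 | 11232 | 27 | 39 |
| $\mathrm{PSU}_3(3)$ | 2 | 12096 | 27 | 32 |
| $\mathrm{PSL}_3(4)$ | 12 | 241920 | 64 | 63 |
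| $\mathrm{PSU}_3(4)$ | 4 | 249600 | 64 | 75 |
| $\mathrm{PSL}_3(8)$ | 6 | 98896896 | 512 | 657 |
| $\mathrm{PSU}_3(8)$ | 18 | 99283968 | 512 | 567 |

Here $O$ is cyclic except for $\mathrm{PSL}_3(4)$ and $\mathrm{PSU}_3(8)$. In those groups the field automorphisms permute transitively the two characters of degree $63$ and the six characters of degree $567$, respectively. So $|O_\psi|$ is $6$ or $3$. Thus $\psi$ is good in all six cases. In each row the cubes of both degrees exceed $|\operatorname{Aut}(S)|$, so (II) holds with $\chi=\mathrm{St}$.

*$S=\mathrm{PSL}_2(q)$ with $q=p^f\ge7$ and $q\ne9$.* Put $e=\gcd(2,q-1)$. Let $\chi_\pm$ be an irreducible character of degree $q\pm1$ associated with a faithful linear character of a cyclic torus of order $n_\pm=(q\mp1)/e$. Both characters are invariant under $\mathrm{PGL}_2(q)$.

A field automorphism $t\mapsto t^{p^j}$, with $j$ a proper divisor of $f$, fixes $\chi_\pm$ only if $p^j\equiv1$ or $-1\pmod{n_\pm}$. This would force $(q-1)/e\le\sqrt q+1$ with $f>1$, and hence $q\in\{4,9\}$. So both stabilizers equal $\mathrm{PGL}_2(q)$, of order $q^3-q$, and both characters are good.

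By (8), $w_D(\chi_+)>1$ for every $D$. If $D\le\mathrm{PGL}_2(q)/S$, then $w_D(\mathrm{St})\ge q^3/(q^3-q)>1$. Otherwise (8) gives $w_D(\chi_-)\ge4(q-1)^3/(q^3-q)>1$. So (II) holds with $d=q+1$.

*$S=A_5$.* All characters are good. Take $d=5$, so that $w_D(\chi)\ge125/120$. If $D=1$, take $\psi(1)=4$, which gives $w_D(\psi)=64/60$. If $D=O$, take $\psi(1)=3$, which gives $w_D(\psi)=216/120$.

*$S=A_6$.* Take for $\chi$ the Steinberg character of degree $d=9$. The characters of degrees $5$ and $8$ have stabilizers $S_6$ and $\mathrm{PGL}_2(9)$ respectively, so they are good.

- If $D=1$, take $\psi(1)=8$. Both weights exceed $1$.
- If $|D|=2$, then $D$ moves a character $\psi$ of degree $5$ or $8$. We get $w_D(\chi)=729/720$ and $w_D(\psi)\ge1000/720$.
- If $D=O$, take $\psi(1)=8$. The product of the weights is $729\cdot4096/1440^2>1$. ∎

### 6.2. The induction

Let $G$ be a counterexample to Theorem B of least order. Since $\mathbf F(G/\Phi(G))=\mathbf F(G)/\Phi(G)$, we have $\Phi(G)=1$. By Gaschütz's theorems, $F=\mathbf F(G)$ is a direct product of abelian minimal normal subgroups and has a complement in $G$.

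Suppose the solvable radical $R$ is nontrivial. Then $F=\mathbf F(R)$, and $R/F$ acts faithfully and completely reducibly on $\operatorname{Irr}(F)$. By (P1), some $\lambda\in\operatorname{Irr}(F)$ satisfies $|R:R_\lambda|^3\ge|R:F|$. It extends to $G_\lambda$, because it is linear and $F$ is complemented. Since $\mathbf F(G/R)=1$, Lemma 6.1 and minimality give
$$b(G)^3\ge|R:F|\,b(G/R)^3\ge|R:F|\,|G:R|=|G:F|,$$
a contradiction. Hence $R=1$.

Let $N=S^n$ be a minimal normal subgroup of $G$. Every product $\theta=\theta_1\times\dots\times\theta_n$ of good characters extends to $G_\theta$. To see this, conjugate in $\operatorname{Aut}(N)$ so that any two factors are either equal or not conjugate under $\operatorname{Aut}(S)$. The stabilizer in $\operatorname{Aut}(N)$ is then a direct product of wreath products $\operatorname{Aut}(S)_\chi\wr S_m$. Each acts on the $m$-th tensor power of a representation extending $\chi$. This extends $\theta$ to $\operatorname{Aut}(N)_\theta$, and we pull the extension back to $G_\theta$.

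If (I) holds for $S$, define $L$ by $L/N=\mathbf F(G/N)$. Otherwise let $L/N$ be the solvable radical of $G/N$. In either case $C_L(N)$ is a solvable normal subgroup of $G$, so it is trivial. Thus $H=L/N$ embeds in $O\wr S_n$. Put $B=H\cap O^n$ and $P=H/B\le S_n$.

**Case (I).** Let $\theta=\chi\times\dots\times\chi$. By (P3),
$$|L|\le|\operatorname{Aut}(S)|^n\,2^{n-1}\le\theta(1)^3.$$
Apply Lemma 6.1 with both normal subgroups equal to $N$. By minimality,
$$b(G)^3\ge\theta(1)^3\,b(G/N)^3\ge|L|\,|G:L|=|G|,$$
a contradiction.

**Case (II).** We filter $B$ by coordinates, as in [19]. Let $D_i\le O$ be the projection to coordinate $i$ of the subgroup of $B$ that is trivial in coordinates $1,\dots,i-1$. Then $|B|=\prod_i|D_i|$. For every product character $\theta$, the same filtration gives
$$|B_\theta|\le\prod_i|(D_i)_{\theta_i}| .$$

Choose $\chi_i,\psi_i$ for $D_i$ as in (II), and choose $\Delta\subseteq\{1,\dots,n\}$ for $P$ as in (P2). Let $\theta$ have factors $\chi_i$ for $i\in\Delta$ and $\psi_i$ for $i\notin\Delta$. Define $\theta'$ by the opposite choices.

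An element fixing $\theta$ preserves the set of coordinates whose factor has degree $d$, so it preserves $\Delta$. Therefore
$$|H:H_\theta|\ge|P:P_\Delta|\prod_i|D_i:(D_i)_{\theta_i}| .$$
It follows that
$$\big(\theta(1)\,|H:H_\theta|\big)^3\ge|P|\prod_i\big(|S|\,|D_i|\,w_{D_i}(\theta_i)\big)=|L|\prod_iw_{D_i}(\theta_i).$$
The same argument applies to $\theta'$. Since $\prod_iw_{D_i}(\chi_i)\,w_{D_i}(\psi_i)\ge1$, one of the two characters, say $\theta$, satisfies
$$\big(\theta(1)\,|L:L_\theta|\big)^3\ge|L|.$$
Finally, $\mathbf F(G/L)=1$. So Lemma 6.1 and minimality give
$$b(G)^3\ge|L|\,b(G/L)^3\ge|G| .$$
This contradiction proves Theorem B. ∎

## References

1. R. Alicki and M. Fannes, *Continuity of quantum conditional information*, J. Phys. A 37 (2004), L55–L57.
2. E. Arıkan, *Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels*, IEEE Trans. Inform. Theory 55 (2009), 3051–3073.
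3. J. Bennett and E. Jeong, *Fourier duality in the Brascamp–Lieb inequality*, arXiv:2011.13762.
4. J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, *Atlas of Finite Groups*, Oxford University Press, 1985.
5. J. P. Cossey, Z. Halasi, A. Maróti and H. N. Nguyen, *On a conjecture of Gluck*, Math. Z. 279 (2015), 1067–1080. Numbering as in arXiv:1402.0366.
6. J. D. Dixon, *The Fitting subgroup of a linear solvable group*, J. Austral. Math. Soc. 7 (1967), 417–424.
7. W. Feit, *Extending Steinberg characters*, Contemp. Math. 153 (1993), 1–9.
8. D. Gluck, *The largest irreducible character degree of a finite group*, Canad. J. Math. 37 (1985), 442–451.
9. D. Gorenstein, R. Lyons and R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, Amer. Math. Soc., 1998.
10. W. T. Gowers, B. Green, F. Manners and T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025), 515–549.
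11. I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.
12. I. M. Isaacs and D. S. Passman, *Groups with representations of bounded degree*, Canad. J. Math. 16 (1964), 299–309.
13. I. M. Isaacs and D. S. Passman, *A characterization of groups in terms of the degrees of their characters*, Pacific J. Math. 15 (1965), 877–903.
14. A. Moretó, *Characters of $p$-groups and Sylow $p$-subgroups*, in Groups St Andrews 2001 in Oxford, Cambridge University Press, 412–421.
15. A. Moretó and T. R. Wolf, *Orbit sizes, character degrees and Sylow subgroups*, Adv. Math. 184 (2004), 18–36.
16. R. Nasser and J. M. Renes, *Polar codes for arbitrary classical-quantum channels and arbitrary cq-MACs*, arXiv:1701.03397.
17. M. A. Nielsen and I. L. Chuang, *Quantum Computation and Quantum Information*, Cambridge University Press, 2000.
18. Á. Seress, *The minimal base size of primitive solvable permutation groups*, J. London Math. Soc. 53 (1996), 243–255.
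19. Y. Yang, *On Gluck's conjecture*, arXiv:2010.08073.
20. B. Zhang, *A proof of Gluck's conjecture*, arXiv:2608.11525.
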